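# The chromatic number of the hyperbolic plane grows like $d/\log d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\chi(\mathbb H^n,d)$ be the least number of colours needed to colour hyperbolic $n$-space so that points at distance exactly $d$ receive different colours. Kahle asked whether $\chi(\mathbb H^2,d)$ is bounded independently of $d$, and Kloeckner asked whether it grows linearly. We show that neither holds: $\chi(\mathbb H^n,d)=\Theta(d/\log d)$ for every fixed $n\ge2$. No regularity of the colour classes is assumed. We also prove that the ordinary and measurable chromatic numbers of $\mathbb H^n$ are equal for every $n\ge 2$ and every $d$.

## 1. Introduction

Throughout, the curvature is $-1$, logarithms are natural, and we work in ZFC. A set is *independent* if it contains no two points at a forbidden distance. We write $\chi_m$ for the chromatic number when the colour classes must be Lebesgue measurable.

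### Previous results

The hyperbolic Hadwiger–Nelson problem was posed by Kahle [9] and studied by Kloeckner [10]. To our knowledge, the best previous bounds are the following.

- $\chi(\mathbb H^2,d)\ge4$ for all $d$ [10]. Exoo and Ismailescu [7] proved the lower bound $5$ for one value $d\approx1.375$.
- $\chi_m(\mathbb H^2,d)\ge6$ for large $d$, by DeCorte and Golubev [5].
- $\chi(\mathbb H^2,d)\le5(\lceil d/\log4\rceil+1)$ for large $d$, by Parlier and Petit [13], improving Kloeckner's linear bound.

Kahle asked whether $\chi(\mathbb H^2,d)$ is bounded, and Kloeckner asked whether it grows linearly; both questions appear in [10]. DeCorte and Golubev asked whether one can prove $\chi_m(\mathbb H^2,d)\to\infty$. For the analogous problem on regular trees with even $d$, Bousquet, Esperet, Harutyunyan and de Joannis de Verclos [2] found the order $d/\log d$.

### New results

**Theorem 1.**

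(a) There are absolute constants $C,d_0$ such that, for every $d\ge d_0$, some nonempty finite set $V\subset\mathbb H^2$ has no independent subset of size greater than $C\frac{\log d}{d}|V|$.

(b) For fixed $n\ge2$ and $d\to\infty$, we have $\chi(\mathbb H^n,d)\le(n-1+o(1))\,d/\log d$.

Since $\mathbb H^2$ embeds isometrically in $\mathbb H^n$, it follows that for large $d$
$$\frac1C\,\frac d{\log d}\ \le\ \chi(\mathbb H^n,d)\ \le\ (n-1+o(1))\frac d{\log d}.$$
This answers all three questions. By (a), the fractional chromatic number has the same order. We do not determine the leading constant.

**Theorem 2.** Let $n\ge2$, $k\in\mathbb N$ and $\mathcal D\subset(0,\infty)$. If $\mathbb H^n$ has a $k$-colouring with no monochromatic pair at a distance in $\mathcal D$, then it has a Lebesgue measurable one. In particular, $\chi(\mathbb H^n,d)=\chi_m(\mathbb H^n,d)$ for all $d>0$.

### Method and credit

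The geometry resembles that behind Eppstein's limitations on hyperbolic graph drawing [6]. A hyperbolic triangle has a bounded core and is exponentially thin elsewhere. Eppstein sees this by sending a vertex to $\infty$ in the half-plane model. He then cuts the triangle into unit layers and counts what each layer can hold.

A similar picture describes the triangle formed by $\infty$ and an edge of length $d$. Suppose the endpoints have log-heights $u,v$ with $|u-v|\le0.7d$. Then the core lies at log-height $(u+v+d)/2+O(1)$. So the edges leaving one layer pass through cores in order $d$ different layers, and each of these constrains a colour class at a different horizontal scale. Each such constraint costs entropy, and a set of density $\alpha$ has only $\log(1/\alpha)$ entropy to spend. Section 3 turns this into a bound for measurable sets. Charging avoided distances to separate scales goes back to Bourgain [1], and the tree argument of [2] is a discrete relative.

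Sections 4 and 5 remove measurability. Euclidean transfer theorems were recently proved by OpenAI [12] for $\mathbb R^2$, by Koshelev, Kupavskii and Voronov [11] for $\mathbb R^3$, and by Davies [4] in dimensions at least four. We follow the scheme of [12], as presented in [11]: take an invariant random colouring, project onto the continuous vectors, and sample. Smoothing by a finitely additive integral also appears in [11], and the final null-set repair has counterparts in [4, 11].

The rigidity theorem behind that scheme requires rotation invariance. We cannot average over all hyperbolic isometries, because they form a non-amenable group. Instead we prove a different rigidity statement, Proposition 7, for the solvable group of translations and dilations fixing $\infty$.

The upper bound in Section 6 combines the checkerboards of [10, 13] with the greedy colouring of [2].

The proofs use only classical results from analysis, the amenability of solvable groups, and the compactness theorem of [3].

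## 2. Coordinates

Put $m=n-1$. Write a point of the upper half-space as $(x,u)\in\mathbb R^m\times\mathbb R$, where $e^u$ is its height. Then
$$\cosh\operatorname{dist}\big((x,u),(x',v)\big)=\cosh(u-v)+\frac{|x-x'|^2}{2e^{u+v}}.$$
So the distance is $d$ exactly when $|u-v|\le d$ and
$$|x-x'|=e^{(u+v)/2}\sqrt{2\cosh d-2\cosh(u-v)}.\tag{1}$$

Identify $\mathbb H^n$ with the solvable group $G$ whose product is
$$(x,u)(x',v)=(x+e^ux',\,u+v).$$
Its identity is $o=(0,0)$. Left multiplications are isometries. Lebesgue measure $dx\,du$, denoted $|\cdot|$, is a right Haar measure, and it has the same null sets as hyperbolic volume.

Put $T_x=(x,0)$ and $D_t=(0,t)$, so that $D_tT_xD_{-t}=T_{e^tx}$. The sphere $S_d$ of radius $d$ about $o$ consists of the points
$$g_{t,\theta}=T_{\rho(t)\theta}D_t,\qquad \rho(t)=e^{t/2}\sqrt{2\cosh d-2\cosh t},$$
where $|t|\le d$ and $\theta\in\mathbb R^m$ is a unit vector. The points at distance $d$ from $p$ are the points $pg$ with $g\in S_d$.

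Call a Borel set $A\subset G$ *almost independent* if $|A\cap Ag^{-1}|=0$ for every forbidden distance $d$ and every $g\in S_d$.

## 3. Almost independent sets are sparse

In this section $n=2$, there is one large forbidden distance $d$, and $C$ denotes absolute constants that may change from line to line.

Divide the horizontal coordinate by $\sqrt{2\cosh d}$, and use $r=u/\log4$ as the vertical coordinate. Condition (1) becomes
$$|x-x'|=2^{r+r'}\beta(r-r'),\qquad \beta(z)=\Big(1-\frac{\cosh(z\log4)}{\cosh d}\Big)^{1/2}.\tag{2}$$
In these coordinates put
$$L=\lfloor d/2\rfloor,\qquad I_0=[0,2^{2L+1}),\qquad B_d=I_0\times[0,L).$$

**Proposition 3.** For large $d$, every almost independent set $A$ satisfies $|A\cap B_d|\le C\frac{\log d}{d}|B_d|$.

### 3.1 The entropy budget on a horizontal line

Let $E\subset I_0$ be a Borel set. For a dyadic interval $J\subset I_0$, let $a_J=|E\cap J|/|J|$. Write the densities of $E$ in the two halves $J_\pm$ of $J$ as $a_J(1\pm\eta_J)$, with $\eta_J=0$ if $a_J=0$. Put
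$$h_J=|E\cap J|\,\eta_J^2.$$

For a dyadic interval $I\subset I_0$, let $Z_I$ be the set of points of $E$ that lie in some dyadic $J\subset I$ with
$$a_J>(|I|/|J|)^{1/8}a_I.$$
Define the *cost* of $E$ in $I$ by
$$\kappa(E,I)=|Z_I|+\sum_{J\subset I}(|J|/|I|)^{1/4}h_J.$$
All such sums run over dyadic intervals and include $J=I$. Rescaling $I$ to $[0,1)$ divides the cost by $|I|$.

**Lemma 4.** With the convention $0\log(1/0)=0$,
$$\sum_{I\subset I_0}\kappa(E,I)\le C\,|E|\log\frac{|I_0|}{|E|}.$$

*Proof.* For $|\eta|\le1$ we have $(1+\eta)\log(1+\eta)+(1-\eta)\log(1-\eta)\ge\eta^2$. Hence replacing an interval $J$ by its two halves increases $\sum|J|\,a_J\log a_J$ by at least $h_J/2$. For the partition $\{I_0\}$ this sum is $-|E|\log(|I_0|/|E|)$, and it is never positive. Therefore
$$\sum_Jh_J\le2|E|\log(|I_0|/|E|).\tag{3}$$
By summing a geometric series, the second terms of the costs total at most $C\sum_Jh_J$. It remains to bound $\sum_I|Z_I|$.

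Fix $x\in E$, and let $I_0\supset I_1\supset\cdots$ be the dyadic intervals containing $x$. For almost every $x\in E$, all the densities $a_{I_i}$ are positive, and
$$\log_2(a_{I_{i+1}}/a_{I_i})\le2|\eta_{I_i}|\le\tfrac1{16}+16\eta_{I_i}^2.$$
If $x\in Z_{I_i}$, there is $i'>i$ with $\log_2(a_{I_{i'}}/a_{I_i})>(i'-i)/8$. Consequently
$$i'-i\le256\sum_{i\le l<i'}\eta_{I_l}^2.$$

Cover $\{i:x\in Z_{I_i}\}$ by disjoint intervals $[i,i')$ of this kind, always starting at the least uncovered index. This gives
$$\#\{i:x\in Z_{I_i}\}\le256\sum_l\eta_{I_l}^2.$$
Integrating over $E$ gives $\sum_I|Z_I|\le256\sum_Jh_J$. Now apply (3). ∎

A set of small cost carries a function that is close to a constant in a weak norm. With $\hat f(\xi)=\int f(x)e^{-2\pi ix\xi}dx$, put
$$\|f\|_*^2=\int_{\mathbb R}|\hat f(\xi)|^2(1+|\xi|)^{-1/2}\,d\xi.$$

**Lemma 5.** Let $E\subset I=[0,1)$ have measure $a>0$, and let $w=a^{-1/2}\mathbf 1_{E\setminus Z_I}$. Then
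$$\|w-\sqrt a\,\mathbf 1_I\|_*^2\le C\kappa(E,I).$$

*Proof.* Put $z=|Z_I|$, $z_J=|Z_I\cap J|/|J|$ and $H_i=\sum_{|J|=2^{-i}}h_J$. Expanding in the Haar basis,
$$\mathbf 1_{E\setminus Z_I}-a\mathbf 1_I=-z\mathbf 1_I+\sum_{i\ge0}\Delta_i,\qquad \Delta_i=\sum_{|J|=2^{-i}}\delta_J(\mathbf 1_{J_+}-\mathbf 1_{J_-}),$$
where $\delta_J=a_J\eta_J-(z_{J_+}-z_{J_-})/2$.

Let $|J|=2^{-i}$. If $a_J>2^{i/8}a$, then $E\cap J\subset Z_I$, so $\delta_J=0$. Otherwise, since $|z_{J_+}-z_{J_-}|/2\le z_J\le a_J$,
$$\delta_J^2\le2a_J(a_J\eta_J^2+z_J)\le2\cdot2^{i/8}a\,(a_J\eta_J^2+z_J).$$
Thus $\|\Delta_i\|_2^2\le2\cdot2^{i/8}a(H_i+z)$.

The function $\Delta_i$ has mean zero on each dyadic interval of length $2^{-i}$. So its compactly supported primitive $U_i$ satisfies $\|U_i\|_2\le2^{-i}\|\Delta_i\|_2$. For $|\xi|\le2^i$ use $|\hat\Delta_i|=2\pi|\xi||\hat U_i|$, and for $|\xi|>2^i$ bound the weight by $2^{-i/2}$. This gives $\|\Delta_i\|_*^2\le C2^{-i/2}\|\Delta_i\|_2^2$.

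By the triangle and Cauchy–Schwarz inequalities,
$$\Big\|\sum_i\Delta_i\Big\|_*^2\le C\sum_i2^{i/8}\|\Delta_i\|_*^2\le Ca\sum_i2^{-i/4}(H_i+z)\le Ca\,\kappa(E,I).$$
Also $\|z\mathbf 1_I\|_*^2\le z^2\le az$. Dividing by $a$ proves the lemma. ∎

### 3.2 Two layers

For integers $0\le j,k<L$, put
$$\Phi(r,r')=2^{r+r'-3}\beta(j-k+r-r').$$
By (2), this is the forbidden horizontal displacement between heights $j+r$ and $k+r'$, measured in units of $2^{j+k+3}$. On $[0,1]^2$ we have $0<\Phi\le1/2$.

Since $L\log4<0.7d$, the function $\beta-1$ and its first four derivatives tend to zero uniformly on $[-L-2,L+2]$ as $d\to\infty$. So for large $d$, uniformly in $j,k$,
$$\partial_r\partial_{r'}\Phi\ge\tfrac1{100}\quad\text{and}\quad\|\Phi\|_{C^4}\le C\qquad\text{on }[-1,2]^2.\tag{4}$$

For bounded measurable real functions $f_r(x)$ and $g_r(x)$ supported in $(x,r)\in[0,1]^2$, define
$$\mathcal B(f,g)=\int_0^1\!\!\int_0^1\!\!\int_{\mathbb R}f_r(x)\,g_{r'}\big(x+\Phi(r,r')\big)\,dx\,dr\,dr'.$$
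We claim that
$$|\mathcal B(f,g)|\le C\Big(\int_0^1\|f_r\|_*^2\,dr\Big)^{1/2}\Big(\int_0^1\|g_r\|_*^2\,dr\Big)^{1/2}.\tag{5}$$

By Plancherel in $x$ and Cauchy–Schwarz in $\xi$, it suffices to show that the operator
$$R_\xi h(r)=\int_0^1e^{2\pi i\xi\Phi(r,r')}h(r')\,dr'$$
has norm at most $C(1+|\xi|)^{-1/2}$ on $L^2[0,1]$. This is Hörmander's estimate [8], and we recall the proof.

Fix a smooth $\zeta\ge0$ supported in $(-1,2)$ and equal to $1$ on $[0,1]$. The quadratic form $\int\zeta|R_\xi h|^2$ has kernel
$$\int\zeta(r)\,e^{2\pi i\xi(\Phi(r,r')-\Phi(r,r''))}\,dr.$$
By (4), the function $r\mapsto(\Phi(r,r')-\Phi(r,r''))/(r'-r'')$ has derivative at least $1/100$ and bounded $C^3$ norm. Two integrations by parts bound the kernel by $C(1+|\xi||r'-r''|)^{-2}$. Schur's test then bounds the form by $C(1+|\xi|)^{-1}\|h\|_2^2$, which proves (5).

For a planar set $A$, write $A_r=\{x:(x,r)\in A\}$.

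**Lemma 6.** Let $I=[0,1)$, and let $A,A'\subset I\times I$ be Borel sets with $\mathcal B(\mathbf 1_A,\mathbf 1_{A'})=0$. Put $K=\int_0^1\kappa(A_r,I)\,dr$ and $K'=\int_0^1\kappa(A'_r,I)\,dr$. Then
$$\int_0^1\!\!\int_0^1|A_r\cap A'_{r'}|\,dr\,dr'\le C(K+K').$$

*Proof.* Let $\varepsilon>0$ be a small absolute constant, fixed below. Call $r$ *good for $A$* if $\kappa(A_r,I)<\varepsilon^2|A_r|$.

For good $r$, let $w_r$ be the function that Lemma 5 associates with $A_r$. Write
$$w_r=\bar w_r+\tilde w_r,\qquad\bar w_r=|A_r|^{1/2}\mathbf 1_I.$$
For other $r$, set all three functions equal to zero. They are jointly measurable, since they are defined by countably many conditions on the functions $r\mapsto|A_r\cap J|$. They also lie in $L^2([0,1]^2)$, because $\|w_r\|_2\le1$, and (5) extends to such functions by continuity.

Define $w',\bar w',\tilde w'$ from $A'$ in the same way. Let $Y$ be the integral of $|A_r|^{1/2}$ over the $r$ that are good for $A$, and define $Y'$ likewise.

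Since $w$ and $w'$ vanish outside $A$ and $A'$ respectively, $\mathcal B(w,w')=0$. We estimate the four terms of its expansion.

- Since $0<\Phi\le1/2$, we have $\mathcal B(\bar w,\bar w')\ge YY'/2$.
- The integral $\int|\hat{\mathbf 1}_I|^2(1+|\xi|)^{1/2}d\xi$ is finite. So the pairing of $\tilde w_r$ with any translate of $\mathbf 1_I$ has absolute value at most $C\|\tilde w_r\|_*\le C\varepsilon|A_r|^{1/2}$. The same holds for $\tilde w'$. Hence $|\mathcal B(\tilde w,\bar w')|+|\mathcal B(\bar w,\tilde w')|\le C\varepsilon YY'$.
- By (5) and Lemma 5, $|\mathcal B(\tilde w,\tilde w')|\le C\sqrt{KK'}$.

Fix $\varepsilon$ so that the two mixed terms total at most $YY'/4$. Then $YY'\le C(K+K')$.

Since $|A_r\cap A'_{r'}|\le|A_r|^{1/2}|A'_{r'}|^{1/2}$, the pairs in which both heights are good contribute at most $YY'$ to the integral in the statement. If $r$ is not good for $A$, then $|A_r|\le\varepsilon^{-2}\kappa(A_r,I)$, and likewise for $A'$. So the remaining pairs contribute at most $\varepsilon^{-2}(K+K')$. ∎

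### 3.3 Proof of Proposition 3

Replace $A$ by $A\cap B_d$. Let $\alpha=|A|/|B_d|$, which we may assume is positive, and let $\alpha_r=|A_r|/|I_0|$.

By almost independence and Fubini's theorem, the set of $(x,r,r')$ for which both $(x,r)$ and $(x+2^{r+r'}\beta(r-r'),r')$ lie in $A$ is null.

Fix $0\le j,k<L$ and a dyadic interval $I\subset I_0$ of length $2^{j+k+3}$. After rescaling, Lemma 6 applies to the parts of $A$ in $I\times[j,j+1)$ and $I\times[k,k+1)$. It gives
$$\int_j^{j+1}\!\!\int_k^{k+1}|A_r\cap A_{r'}\cap I|\,dr'\,dr\le C\int_j^{j+1}\!\kappa(A_r,I)\,dr+C\int_k^{k+1}\!\kappa(A_r,I)\,dr.$$

Sum over $I$, $j$ and $k$. For fixed $j$, different values of $k$ use intervals of different lengths, and symmetrically. So each pair consisting of a layer and an interval is charged at most twice. By Lemma 4 and the concavity of $t\log(1/t)$,
$$\int_0^L\!\!\int_0^L|A_r\cap A_{r'}|\,dr\,dr'\le C|I_0|\int_0^L\alpha_r\log\frac1{\alpha_r}\,dr\le C|I_0|\,L\alpha\log\frac1\alpha.$$

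The left side equals $\int_{I_0}\big(\int_0^L\mathbf 1_A(x,r)\,dr\big)^2dx$, which is at least $|I_0|L^2\alpha^2$. Hence $L\alpha\le C\log(1/\alpha)$. Either $\alpha\le1/L$, or this inequality gives $\alpha\le C(\log L)/L$. ∎

## 4. Rigidity for translations and dilations

We return to general $n\ge2$ and the coordinates of Section 2. Let $\pi$ be a unitary representation of $G$ on a complex Hilbert space $\mathcal H$. We assume no continuity or measurability of $\pi$.

For a subgroup $\Gamma\subset G$, let $\mathcal H(\Gamma)$ be the closed subspace of vectors $w$ for which $g\mapsto\pi(g)w$ is norm continuous on $\Gamma$. If $\Gamma$ is normal, then $\mathcal H(\Gamma)$ and its orthogonal complement are $G$-invariant. This applies to $G$, to $N=\{T_x:x\in\mathbb R^m\}$, and to each $N_\theta=\{T_{x\theta}:x\in\mathbb R\}$. Let $P$ be the orthogonal projection onto $\mathcal H(G)$.

**Proposition 7.** Let $d>0$ and $f\in\mathcal H$. If $\langle\pi(g)f,f\rangle=0$ for all $g\in S_d$, then $\langle\pi(g)Pf,Pf\rangle=0$ for all $g\in S_d$.

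To average non-measurable functions, fix an invariant mean on the discrete abelian group $\mathbb R/\mathbb Z$. For a bounded function $F:\mathbb R\to\mathbb C$ of bounded support, let $M[F]$ be the mean of $t\mapsto\sum_{k\in\mathbb Z}F(t+k)$. The averaging variable will always be $t$.

The functional $M$ is linear, positive and translation invariant. By uniqueness of Haar measure, it equals the Lebesgue integral on $C_c(\mathbb R)$. Positivity gives the Cauchy–Schwarz inequality for $M$. Comparison with continuous functions shows that $M[F]=0$ whenever $\{t:|F(t)|\ge\varepsilon\}$ is finite for every $\varepsilon>0$.

Fix a continuous function $\psi\ge0$ with compact support in $(-d,d)$, and put
$$\Lambda_\theta(w)=M\big[\psi(t)\langle\pi(g_{t,\theta})w,w\rangle\big].$$
This quantity is additive over components of $w$ in mutually orthogonal $G$-invariant subspaces.

**Lemma 8.** If $w\in\mathcal H(N)$ and $w\perp\mathcal H(G)$, then $\Lambda_\theta(w)=0$.

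*Proof.* For real $\zeta\in C_c(\mathbb R)$, define a vector $W$ by
$$\langle W,z\rangle=M[\zeta(t)\langle\pi(D_t)w,z\rangle]\qquad(z\in\mathcal H).$$
It lies in the closed invariant subspace $\mathcal H(N)\cap\mathcal H(G)^\perp$. Translation invariance of $M$ gives
$$\|\pi(D_h)W-W\|\le\|\zeta(\cdot-h)-\zeta\|_1\|w\|.$$
So $W$ is continuous under dilations as well as under $N$. Hence $W\in\mathcal H(G)$, and therefore $W=0$.

The map $t\mapsto\psi(t)\pi(T_{-\rho(t)\theta})w$ is continuous and compactly supported. It is therefore a uniform limit of finite sums $\sum_i\zeta_i(t)z_i$, with $z_i\in\mathcal H$ and real $\zeta_i\in C_c(-d,d)$. For each such sum we have just shown that $M[\langle\pi(D_t)w,\sum_i\zeta_i(t)z_i\rangle]=0$. Passing to the limit gives $\Lambda_\theta(w)=0$. ∎

**Lemma 9.** If $w\perp\mathcal H(N_\theta)$, then $\Lambda_\theta(w)=0$.

*Proof.* Write $g_t=g_{t,\theta}$. Let $X$ be the compact dual group of the *discrete* group $\mathbb R$, and let $\lambda$ be its Haar probability measure. Let $X_0\subset X$ be the $\sigma$-compact set of characters that are continuous in the usual topology. All measures on $X$ below are finite regular Borel measures, and $\hat\sigma(x)=\int_X\gamma(x)\,d\sigma(\gamma)$.

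The spectral theorem gives a projection-valued measure $\Pi$ on $X$ with $\pi(T_{x\theta})=\int\gamma(x)\,d\Pi(\gamma)$. Let $\sigma_z=\langle\Pi(\cdot)z,z\rangle$ be the spectral measure of a vector $z$. By dominated convergence, $\Pi(X_0)w\in\mathcal H(N_\theta)$. Hence $\sigma_w(X_0)=0$.

Applying an element of $N$ to a vector does not change its spectral measure. For dilations we have
$$\hat\sigma_{\pi(D_t)z}(x)=\hat\sigma_z(e^{-t}x).\tag{6}$$
So $D_t$ transports spectral measures by an automorphism of $X$, and this automorphism preserves $\lambda$. Consequently $\mathcal H$ is the orthogonal sum of two $G$-invariant subspaces: the vectors with $\sigma_z\ll\lambda$, and those with $\sigma_z\perp\lambda$. The spectral measures of both components of $w$ vanish on $X_0$. We may therefore treat two cases separately.

*Case 1: $\sigma_w\ll\lambda$.* Put $w_t=\psi(t)\pi(g_t)w$, with $w_t=0$ for $|t|\ge d$. Fix $h\ne0$. The function
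$$x\mapsto\langle\pi(T_{x\theta}D_h)w,w\rangle$$
is the Fourier transform of the complex measure $\langle\Pi(\cdot)\pi(D_h)w,w\rangle$, which is absolutely continuous with respect to $\lambda$. By the Riemann–Lebesgue lemma on $X$, for each $\varepsilon>0$ its modulus is at least $\varepsilon$ at only finitely many $x$.

For $t,t+h\in(-d,d)$, the element $g_t^{-1}g_{t+h}$ has the form $T_{x\theta}D_h$. Each such element $g$ arises from at most two values of $t$. Indeed, $g\neq o$, and $g_t^{-1}$ is at distance $d$ from both $o$ and $g$. All three points lie in the hyperbolic plane $\{(x\theta,u):x,u\in\mathbb R\}$, where two distinct circles meet at most twice.

Thus $|\langle w_{t+h},w_t\rangle|\ge\varepsilon$ for only finitely many $t$, for each $\varepsilon>0$. So $M[\langle w_{t+h},w_t\rangle]=0$ for every $h\ne0$. By translation invariance and Cauchy–Schwarz, for every positive integer $k$,
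$$|\Lambda_\theta(w)|^2=\Big|M\Big[\Big\langle\frac1k\sum_{i=1}^kw_{t+i/k},\,w\Big\rangle\Big]\Big|^2\le(2d+1)\|w\|^2\,M\Big[\Big\|\frac1k\sum_{i=1}^kw_{t+i/k}\Big\|^2\Big].$$
The last mean equals $M[\|w_t\|^2]/k$. Letting $k\to\infty$ gives $\Lambda_\theta(w)=0$.

*Case 2: $\sigma_w\perp\lambda$ and $\sigma_w(X_0)=0$.* Write $\sigma=\sigma_w$ and $\sigma^t=\sigma_{\pi(D_t)w}$. Let $\sigma^t\wedge\sigma$ be the largest measure dominated by both, and let $b(t)$ be its total mass. Define positive measures $\nu$ and $\tau$ by
$$\int F\,d\nu=M\Big[\psi(t)\int F\,d\sigma^t\Big],\qquad\int F\,d\tau=M\Big[\psi(t)\int F\,d(\sigma^t\wedge\sigma)\Big]$$
for $F\in C(X)$. Then $\tau\le\nu$ and $\tau\le(\int\psi)\,\sigma$.

By (6) and translation invariance,
$$\hat\nu(\pm e^y)=M\big[\psi(t+y)\,\hat\sigma(\pm e^{-t})\big].$$
The right side is continuous in $y$. So the positive-definite function $\hat\nu$ is continuous on $\mathbb R\setminus\{0\}$.

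A theorem of F. Riesz [14] states that every measurable positive-definite function on $\mathbb R$ agrees almost everywhere with the Fourier transform of a finite positive measure on $\mathbb R$. Apply it to $\hat\nu$, and regard the resulting measure as a measure $\nu_0$ concentrated on $X_0$. By continuity, $\hat\nu=\hat\nu_0$ at every $x\ne0$. Since $\hat\lambda=\mathbf 1_{\{0\}}$, uniqueness of Fourier transforms gives $\nu=\nu_0+c\lambda$ for a constant $c$.

It follows that $\nu\perp\sigma$, and hence $\tau=0$. In particular $M[\psi b]=0$.

By the Hahn decomposition, for each $t$ there is a Borel set $E\subset X$ with $\sigma^t(E)+\sigma(X\setminus E)=b(t)$. Then
$$\langle\pi(g_t)w,w\rangle=\langle\pi(T_{\rho(t)\theta})\Pi(E)\pi(D_t)w,\,w\rangle+\langle\pi(g_t)w,\,\Pi(X\setminus E)w\rangle.$$
Each term has modulus at most $\|w\|\sqrt{b(t)}$. Hence
$$|\Lambda_\theta(w)|\le2\|w\|\,M[\psi]^{1/2}M[\psi b]^{1/2}=0.\qquad∎$$

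*Proof of Proposition 7.* Write $f=Pf+w_1+w_2$, with $w_1\in\mathcal H(N)\cap\mathcal H(G)^\perp$ and $w_2\perp\mathcal H(N)$. Let $Q_\theta$ be the orthogonal projection onto $\mathcal H(N_\theta)$.

The function $\varphi(g)=\langle\pi(g)Pf,Pf\rangle$ is continuous, and $\Lambda_\theta(f)=0$ by hypothesis. Lemmas 8 and 9 therefore give
$$\Big|\int\psi(t)\varphi(g_{t,\theta})\,dt\Big|=|\Lambda_\theta(Q_\theta w_2)|\le\|Q_\theta w_2\|^2\int\psi.\tag{7}$$

If $m=1$, then $N_\theta=N$ and the right side is zero.

If $m\ge2$, fix $\theta$ and choose unit vectors $\theta_i\to\theta$ such that any $m$ of them are linearly independent. Each $Q_{\theta_i}$ commutes with $\pi(G)$, so it preserves every $\mathcal H(N_{\theta_j})$. Being self-adjoint, it commutes with every $Q_{\theta_j}$. The product of any $m$ of these projections is then the projection onto the intersection of their ranges, which is $\mathcal H(N)$. So on $\mathcal H(N)^\perp$, every finite sum of them is at most $m-1$ times the identity. Therefore
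$$\sum_i\|Q_{\theta_i}w_2\|^2\le(m-1)\|w_2\|^2.$$
Apply (7) to $\theta_i$ and let $i\to\infty$.

In both cases $\int\psi(t)\varphi(g_{t,\theta})\,dt=0$ for all $\theta$ and all admissible $\psi$. By continuity, $\varphi$ vanishes on $S_d$. ∎

## 5. Proofs of Theorem 1(a) and Theorem 2

Let $S$ be the union of the spheres $S_d$ over the forbidden distances. Suppose that $G$, as a discrete group, acts by homeomorphisms on a compact Hausdorff space $\Omega$ and preserves a Radon probability measure $\mu$. Let $\pi(g)f(\omega)=f(g^{-1}\omega)$ on $L^2(\mu)$, and let $P$ be as in Section 4. Note that $P1=1$, so $\int Pf\,d\mu=\int f\,d\mu$.

**Lemma 10.** Let $f:\Omega\to[0,1]$ be Borel, with $\langle\pi(g)f,f\rangle=0$ for all $g\in S$. There is a jointly measurable $F:G\times\Omega\to[0,1]$ such that:

1. for every $p\in G$, we have $F(p,\cdot)=\pi(p)Pf$ almost everywhere;
2. for almost every $\omega$, the Borel set $A(\omega)=\{p:F(p,\omega)>0\}$ is almost independent.

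*Proof.* The nearest-point map $\mathbb C\to[0,1]$ is $1$-Lipschitz. Composing a function with it preserves membership in $\mathcal H(G)$ and does not increase the distance to $f$. Since $Pf$ is the unique point of $\mathcal H(G)$ nearest to $f$, we get $0\le Pf\le1$.

The map $p\mapsto\pi(p)Pf$ is continuous from the separable metric space $G$ to $L^2(\mu)$. For each $i$, approximate it uniformly within $2^{-i}$ by a map that is constant on the parts of a countable Borel partition of $G$. Choose $[0,1]$-valued Borel representatives for its values. Let $F$ be the pointwise upper limit of these approximations. For each $p$ the errors are summable, so property 1 holds.

By Proposition 7, for $p\in G$ and $g\in S$,
$$\int F(p,\omega)F(pg,\omega)\,d\mu(\omega)=\langle\pi(g)Pf,Pf\rangle=0.$$
By Fubini's theorem, for almost every $\omega$ the set $A=A(\omega)$ satisfies $|A\cap Ag^{-1}|=0$ for all $g$ in a fixed countable dense subset of $S$. For compact $B$, the function $g\mapsto|B\cap A\cap Ag^{-1}|$ is continuous, by continuity of translation in $L^1_{\rm loc}$. So the conclusion extends to all $g\in S$. ∎

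*Proof of Theorem 1(a).* Take $n=2$ and $d$ large. Suppose that every finite set $V\subset G$ has an independent subset of size at least $\alpha|V|$. It suffices to show that $\alpha\le C(\log d)/d$.

The discrete group $G$ is solvable, hence amenable. So there is a net of nonempty finite sets $V_\iota$ with $|V_\iota g\,\triangle\,V_\iota|/|V_\iota|\to0$ for every $g\in G$. Choose independent sets $W_\iota\subset V_\iota$ with $|W_\iota|\ge\alpha|V_\iota|$.

Let $\Omega\subset\{0,1\}^G$ be the compact space of all independent sets, on which $G$ acts by left multiplication. Let $\mu_\iota$ be the law of $p^{-1}W_\iota$ for $p$ uniform in $V_\iota$, and let $\mu$ be a weak-$*$ cluster point of this net. Then $\mu$ is $G$-invariant.

The continuous function $f(\omega)=\mathbf 1[o\in\omega]$ has integral at least $\alpha$. Also $\pi(g)f(\omega)=\mathbf 1[g\in\omega]$, so Lemma 10 applies. It gives
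$$\int|A(\omega)\cap B_d|\,d\mu(\omega)\ge\int_{B_d}\int F(p,\omega)\,d\mu(\omega)\,dp\ge\alpha|B_d|.$$
By Proposition 3, the integrand on the left is at most $C\frac{\log d}{d}|B_d|$ for almost every $\omega$. (The linear change of coordinates in Section 3 preserves ratios of measures.) Hence $\alpha\le C(\log d)/d$. ∎

*Proof of Theorem 2.* Let $\Omega\subset\{1,\dots,k\}^G$ be the nonempty compact space of proper colourings, with the action $(g\omega)(p)=\omega(g^{-1}p)$. By amenability it carries an invariant Radon probability measure.

Apply Lemma 10 to each $f_i(\omega)=\mathbf 1[\omega(o)=i]$. Since $\sum_iPf_i=1$, Fubini's theorem shows that for almost every $\omega$ the resulting $k$ almost independent sets cover almost all of $G$. Fix such an $\omega$. Remove overlaps, and add the uncovered null set to one class. This gives a Borel partition $A_1,\dots,A_k$ of $G$ into almost independent sets.

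Choose an ultrafilter $\mathcal U$ on $G$ containing every measurable set that has Lebesgue density one at $o$. It contains no null set. For each $p\in G$, the sets $A_ip^{-1}$ partition $G$. Give $p$ the unique colour $i$ for which $A_ip^{-1}\in\mathcal U$.

For $g\in S$, the set
$$A_ip^{-1}\cap A_i(pg)^{-1}=(A_i\cap A_ig^{-1})p^{-1}$$
is null. So $p$ and $pg$ receive different colours, and the colouring is proper.

If $p$ is a density point of $A_i$, then $o$ is a density point of $A_ip^{-1}$, because right multiplication is a diffeomorphism. So $p$ receives colour $i$. By the Lebesgue density theorem, the $i$th colour class differs from $A_i$ by a null set, and is therefore measurable. ∎

## 6. Proof of Theorem 1(b)

Fix $m=n-1$ and let $d$ be large. Let $q$ be an even integer nearest to $(d/\log^2d)^{1/m}$, and put $K=2\sqrt m+1$. We may assume that $q>4K^2$.

For $j\in\mathbb Z$, let *slab $j$* be the region $j\log q\le u<(j+1)\log q$. Cut it into *cells* by the horizontal cubes
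$$\ell_j\big(z+[-\tfrac12,\tfrac12)^m\big),\quad z\in\mathbb Z^m,\qquad\text{where }\ \ell_j=\frac{q^je^{d/2}}{2\sqrt m}.$$
In each coordinate, the walls between these cubes lie at $\ell_j(\mathbb Z+\frac12)$.

By (1), two points of slab $j$ at distance $d$ satisfy
$$|x-x'|\ge q^j\sqrt{e^d-2q}>\sqrt m\,\ell_j.$$
So every cell is independent. Call two cells *adjacent* if they contain points at distance $d$. It suffices to colour this graph of cells.

Fix a cell in slab $j$ with horizontal centre $x_0$. We count its neighbours in the slabs $j+i$ with $i\ge0$. Necessarily $i\le d/\log q+1$. By (1), a pair of points witnessing adjacency has $|x-x'|\le q^{j+1+i/2}e^{d/2}$. So the cube of the neighbour meets the closed sup-norm ball about $x_0$ of radius
$$R_i=K\ell_jq^{1+i/2}.$$

For $i\le2$, this leaves $O_m(q^m)$ possible neighbours.

For $i\ge3$ we have $2R_i<\ell_{j+i}$, so there are at most $2^m$ neighbours in slab $j+i$. There is at most one unless some coordinate of $x_0$ is within $R_i$ of a wall of that slab. In that case, call $i$ *exceptional* for that coordinate.

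Suppose that $3\le i<i'$ are exceptional for the same coordinate. Since $q$ is even, the walls of slab $j+i'$ lie in $\ell_{j+i}\mathbb Z$. They are therefore at distance at least $\ell_{j+i}/2$ from the walls of slab $j+i$. Hence $\ell_{j+i}/2\le R_i+R_{i'}\le2R_{i'}$, which gives
$$q^i\le4Kq^{1+i'/2}\le q^{2+i'/2}.$$
Thus $i'-4\ge2(i-4)$. So each coordinate has only $O(\log d)$ exceptional values in the relevant range.

Every cell therefore has at most
$$\frac d{\log q}+O_m(q^m+\log d)=(m+o(1))\frac d{\log d}$$
neighbours in its own slab or higher slabs. Any finite set of cells can be coloured greedily, from the highest slab downwards, with one more colour than this bound. By the de Bruijn–Erdős theorem [3], a graph is $k$-colourable if all its finite subgraphs are. Hence $\chi(\mathbb H^n,d)\le(n-1+o(1))\,d/\log d$. ∎
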